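\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\1}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\sym}{\mathbf m}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Twisted paraproducts]{Twisted paraproducts in non-homogeneous martingale settings: all dimensions and all exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study paraproducts in which each factor is averaged in its own variable. We prove that they converge almost everywhere and are bounded from $L^{p_1}\times\dots\times L^{p_d}$ to $L^r$, $1/r=\sum 1/p_j$, for all $d\ge2$ and all $p_j\in(1,\infty)$, with constants independent of the lattices. The same bounds follow for the corresponding singular integrals in $\R^d$. This removes the restrictions $d=2$ and $r<2$ from a theorem of Kova\v c. The main tool is an exponential inequality for two martingales in different variables.
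\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notation}

\begin{list}{}{\setlength{\labelwidth}{55pt}\setlength{\leftmargin}{62pt}\setlength{\itemsep}{.3pc}}
\item[$\X$] product $\X_1\times\dots\times\X_d$ of intervals, bounded or not.
\item[$\cL^j_k$] generation $k$ of the lattice in $\X_j$.
\item[$\E^j_k$, $\Delta^j_k$] expectation and martingale difference in the variable $x_j$.
\item[$M^jF$] maximal function in the variable $x_j$, $M^jF=\sup_k|\E^j_kF|$.
\item[$\Delta_kf$] increment $f_k-f_{k-1}$ of a sequence $f=\{f_k\}$.
\item[$f^*$, $Sf$] $\sup_k|f_k|$ and $(\sum_k|\Delta_kf|^2)^{1/2}$.
\item[$V^s$] variation of order $s$, see \eqref{var}.
\item[$\fint_I$] average over $I$.
\end{list}

\section{Introduction and main objects}

In \cite{Tr} S.~Treil worked out the $L^p$ theory of martingale paraproducts on an arbitrary lattice of intervals, and named the multi-parameter theory as a part of his original goal. When there are several variables, each with its own lattice, a product of functions can be split into paraproducts in more than one way. Besides tensor products of the usual paraproducts one meets the \emph{twisted paraproducts}
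\begin{equation}\label{pi}
\pi(F_1,\dots,F_d)=\sum_{k\in\Z}(\E^1_{k-1}F_1)\cdots(\E^{d-1}_{k-1}F_{d-1})\,\Delta^d_kF_d ,
\end{equation}
which are the subject of this paper. Every $F_j$ depends on all the variables, but it is averaged only in $x_j$. So the terms of \eqref{pi} are not martingale differences, and the usual square function argument fails even for dyadic lattices.

Our results are listed below. Throughout the list $1/r=\sum_j1/p_j$.

\begin{itemize}
\item For every $d\ge2$ and all $p_j\in(1,\infty)$ the operator $\pi$ is bounded from $L^{p_1}\times\dots\times L^{p_d}$ to $L^r$, with a constant that does not depend on the lattices. The series converges a.e., and its partial sums have variation of any order $s>2$ in $L^r$ (Theorem \ref{t.main}). One can take $p_j=1$ if $L^1$ is replaced by the martingale Hardy space. No $p_j$ can be infinite (Section \ref{s.ex}).

\item For the same exponents the singular integral
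\begin{equation}\label{sio}
\operatorname{p.v.}\int_{\R^d}F_1(x-t_1e_1)\cdots F_d(x-t_de_d)\,\mathcal K(t)\,dt
\end{equation}
is bounded, for any smooth Calder\'on--Zygmund kernel $\mathcal K$ in $\R^d$ (Theorem \ref{t.sio}). Here $e_j$ are the coordinate vectors.

\item The twisted paraproduct of two bounded functions is locally exponentially integrable (Corollary \ref{c.exp}). All the other bounds are deduced from the inequality behind this fact, Theorem \ref{t.exp}.

\item The ergodic--martingale paraproducts of Kova\v c and Stip\v ci\'c converge a.e.\ (Theorem \ref{t.erg}). This was left open in \cite{KSt}.
\end{itemize}

Let us describe what was known. For $d=2$ the operator \eqref{sio} was singled out by Demeter and Thiele \cite{DeT} as the case of the two-dimensional bilinear Hilbert transform that their time-frequency methods did not reach. Kova\v c \cite{K} proved that it and its dyadic model are bounded if $r<2$; a part of this range relies on a decomposition due to Bernicot \cite{Be}. The case $r\ge2$ was left open. For general filtrations Kova\v c and \v Skreb \cite{KSk} obtained bounds in a smaller range, again with $d=2$ and $r<2$. The recent estimate \cite{OA} for the more singular triangular Hilbert transform is also bilinear, with $r=3/2$.

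In any dimension the form dual to \eqref{sio} is a singular Brascamp--Lieb form with cubical structure, in which only $d+1$ vertices of the cube carry functions. Cubical forms were estimated by Durcik and Thiele \cite{DT} and by Durcik, Slav\'ikov\'a and Thiele \cite{DST}. The range in \cite{DST} requires all exponents to exceed $2^{d-1}$, and for $d\ge3$ no $d+1$ such exponents satisfy the H\"older relation. As far as we know, our bounds are new, even in the dyadic and Euclidean cases, whenever $d\ge3$ or $r\ge2$.

Several ingredients of the proof are borrowed. The monotonicity of box norms under subdivision comes from \cite{K}, and so does the passage from martingales to convolutions. Theorem \ref{t.exp} is a substitute for the exponential supermartingale, as used for example in \cite{CWW}. The step from two factors to $d$ factors is the integration argument of rough path theory \cite{Y,Ly,Gu}. For a single filtration, estimates like Theorem \ref{t.area} are in \cite{DMT,KZ}. The new point is to apply a box norm to the \emph{exponential} of the paraproduct, and to weight it with Szeg\H o kernels so that it stays monotone.

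\subsection{Lattices, expectations and variation}
We use the lattices of \cite{Tr}. Thus for $k\in\Z$ the generation $\cL^j_k$ is a partition of $\X_j$ into bounded non-trivial intervals, and each $I\in\cL^j_k$ is a union of finitely many intervals of $\cL^j_{k+1}$, possibly just one. We call them the children of $I$. Nothing is assumed about their number or their lengths.

The operator $\E^j_k$ averages in $x_j$ over the intervals of $\cL^j_k$, the other variables being fixed, and $\Delta^j_k=\E^j_k-\E^j_{k-1}$. By Doob's inequality $\|M^jF\|_p\le p'\|F\|_p$ for $p>1$, while $\|M^jF\|_1$ is the norm of the martingale Hardy space in the variable $x_j$.

For an array $a=\{a_{m,n}\}_{m<n}$ and $s\ge1$ put
\begin{equation}\label{var}
V^s(a)=\sup_{n_0<n_1<\dots<n_L}\Bigl(\sum_{i=1}^L|a_{n_{i-1},n_i}|^s\Bigr)^{1/s}.
\end{equation}
For a sequence $f$ we apply this to $a_{m,n}=f_n-f_m$. By $V^s(\pi)$ we mean the variation of the array $\pi_{m,n}$, where $\pi_{m,n}$ is the sum of the terms of \eqref{pi} with $m<k\le n$.

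\subsection{Martingales on a box}\label{s.box}
Most of the work is done with the generations $0,\dots,N$ on one box $R=I_1\times\dots\times I_d$, $I_j\in\cL^j_0$. We rescale so that all $|I_j|=1$. No constant will depend on $N$ or on the lattices.

A \emph{$j$-martingale} is a sequence $f=\{f_k\}_{k=0}^N$ of real integrable functions on $R$ such that $f_k=\E^j_kf_N$. It is an ordinary martingale for the filtration in which all variables except $x_j$ are known from the start. So we can use the following classical inequalities, see \cite{Bu,Da,Ga}. If $f_0=0$, $h_k\ge0$ and $1\le p<\infty$, then
\begin{gather}
C_p^{-1}\|Sf\|_p\le\|f^*\|_p\le C_p\|Sf\|_p,\label{bdg}\\
\Bigl\|\sum_k\E^j_{k-1}h_k\Bigr\|_p\le C_p\Bigl\|\sum_kh_k\Bigr\|_p,\label{doob}\\
\int_R\exp\bigl(c(Sf)^2\bigr)\le2\qquad\text{if }f^*\le1,\label{garsia}
\end{gather}
where $c>0$ is an absolute constant.

For two sequences with $f_0=g_0=0$ we write
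\[
\Pi(f,g)=\sum_{k=1}^Nf_{k-1}\Delta_kg=\sum_{k=1}^N(g_N-g_k)\Delta_kf .
\]
These two expressions show that
\begin{equation}\label{bv}
|\Pi(f,g)|\le f^*\,V^1(g),\qquad|\Pi(f,g)|\le2V^1(f)\,g^* .
\end{equation}

\section{An exponential estimate}\label{s.exp}

In this section and the next one $d=2$, the points of $R$ are denoted by $(x,y)$, $f$ is a $1$-martingale, and $g$ is a $2$-martingale.

\subsection{An inequality in Hilbert space}

\begin{lm}\label{l.hilb}
There is an absolute constant $K$ with the following property. Let $B$ be an operator on a real Hilbert space, $\|B\|\le1$. Let $\lambda_i>0$ be finitely many numbers with sum $1$, and let $|a_i|,|b_i|\le1/20$. Put
\begin{gather*}
a=\sum\lambda_ia_i,\qquad b=\sum\lambda_ib_i,\qquad u_i=a_i-a,\qquad v_i=b_i-b,\\
U_i=e^{-K(u_i^2+v_i^2)}\,e^{(u_i+v_i)B}.
\end{gather*}
Then for any vectors $\xi_i$
\begin{equation}\label{hilb}
\frac{\|\sum\lambda_iU_i\xi_i\|^2}{1-ab}\le\sum\lambda_i\frac{\|\xi_i\|^2}{1-a_ib_i}.
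\end{equation}
\end{lm}

\begin{proof}
Fix a unit vector $\zeta$, and for $|u|,|v|\le1/10$ let
\[
\phi(u,v)=\frac{1-(a+u)(b+v)}{1-ab}\,\bigl\|e^{(u+v)B^*}\zeta\bigr\|^2 .
\]
We have $\phi(0,0)=1$. The differential of $\phi$ at the origin is
\[
L(u,v)=2(u+v)\langle B^*\zeta,\zeta\rangle-\frac{bu+av}{1-ab},
\]
so $|L(u,v)|\le1/2$ on our square. The second derivatives of $\phi$ are bounded there by an absolute constant. Hence, for an absolute $K$,
\[
\phi\le1+L+K(u^2+v^2)\le(1+L)\,e^{2K(u^2+v^2)}.
\]
Since $L$ is linear and $\sum\lambda_iu_i=\sum\lambda_iv_i=0$, it follows that
\[
\sum\lambda_i(1-a_ib_i)\|U_i^*\zeta\|^2\le(1-ab)\sum\lambda_i\bigl(1+L(u_i,v_i)\bigr)=1-ab .
\]
The Cauchy--Schwarz inequality now gives
\[
\Bigl|\sum\lambda_i\langle\xi_i,U_i^*\zeta\rangle\Bigr|^2\le(1-ab)\sum\lambda_i\frac{\|\xi_i\|^2}{1-a_ib_i},
\]
and we take the supremum over $\zeta$.
\end{proof}

\subsection{The main inequality}

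\begin{thm}\label{t.exp}
Let $f_0=g_0=0$ and $f^*,g^*\le1/20$. Then
\[
\Bigl(\int_R\exp\bigl(\Pi(f,g)-K(Sf)^2-K(Sg)^2\bigr)\Bigr)^4\le1+2\|f_N\|_2^2+2\|g_N\|_2^2 .
\]
\end{thm}

\begin{proof}
We refine the two variables in turn, starting with $y$. For $0\le k\le l\le N$ with $l\le k+1$ let
\[
W_{k,l}=\exp\Bigl(\sum_{i>l}\bigl(f_{i-1}\Delta_ig-K(\Delta_ig)^2\bigr)-K\sum_{i>k}(\Delta_if)^2\Bigr).
\]
Then $W_{0,0}$ is the function to be integrated, $W_{N,N}=1$, and
\begin{align}
W_{k,k}&=W_{k,k+1}\exp\bigl(f_k\Delta_{k+1}g-K(\Delta_{k+1}g)^2\bigr),\label{ystep}\\
W_{k,k+1}&=W_{k+1,k+1}\exp\bigl(-K(\Delta_{k+1}f)^2\bigr).\label{xstep}
\end{align}

Consider a rectangle $I\times J\subset R$ with $I\in\cL^1_k$, $J\in\cL^2_l$. On this rectangle $f_k$ and $g_l$ are equal to
\[
f_I(y):=\fint_If_N(x,y)\,dx\qquad\text{and}\qquad g_J(x):=\fint_Jg_N(x,y)\,dy .
\]
Writing $W=W_{k,l}$, define
\[
\cB_{k,l}(I,J)=\fint_{I\times I}\fint_{J\times J}
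\frac{W(x,y)W(x',y)W(x,y')W(x',y')}{\bigl(1-f_I(y)f_I(y')\bigr)\bigl(1-g_J(x)g_J(x')\bigr)}\,dy\,dy'dx\,dx' ,
\]
and let $\cB_{k,l}$ be the sum of $|I|\,|J|\,\cB_{k,l}(I,J)$ over all such rectangles. We claim that
\begin{equation}\label{mono}
\cB_{k,k}\le\cB_{k,k+1}\le\cB_{k+1,k+1},\qquad0\le k<N.
\end{equation}

For $|z|<1$ let $\kappa(z)=(1,z,z^2,\dots)\in\ell^2$, and let $B$ be the backward shift in $\ell^2$. Then
\[
\langle\kappa(z),\kappa(z')\rangle=\frac1{1-zz'},\qquad B\kappa(z)=z\kappa(z).
\]
The first identity shows that
\begin{equation}\label{square}
\cB_{k,l}(I,J)=\fint_{I\times I}\frac{\bigl\|\fint_JW(x,y)W(x',y)\kappa(f_I(y))\,dy\bigr\|^2}{1-g_J(x)g_J(x')}\,dx\,dx' .
\end{equation}
The second one lets us replace multiplication by the rough function $f_I(y)$ with the operator $B$, which does not depend on $y$.

To prove the first inequality in \eqref{mono}, take $I\in\cL^1_k$, $J\in\cL^2_k$, and fix $x,x'\in I$. Let $J_i$ be the children of $J$. We apply Lemma \ref{l.hilb} with
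\begin{gather*}
\lambda_i=|J_i|/|J|,\qquad a_i=g_{J_i}(x),\qquad b_i=g_{J_i}(x'),\\
\xi_i=\fint_{J_i}W_{k,k+1}(x,y)W_{k,k+1}(x',y)\kappa(f_I(y))\,dy .
\end{gather*}
Here $a=g_J(x)$, $b=g_J(x')$, and for $y\in J_i$ we have $u_i=\Delta_{k+1}g(x,y)$, $v_i=\Delta_{k+1}g(x',y)$. Also
\[
U_i\kappa(f_I(y))=\exp\bigl(f_I(y)(u_i+v_i)-K(u_i^2+v_i^2)\bigr)\,\kappa(f_I(y)),
\]
so by \eqref{ystep}
\[
\fint_JW_{k,k}(x,y)W_{k,k}(x',y)\kappa(f_I(y))\,dy=\sum\lambda_iU_i\xi_i .
\]
Averaging \eqref{hilb} in $x,x'$ and using \eqref{square} we get
\[
\cB_{k,k}(I,J)\le\sum\lambda_i\cB_{k,k+1}(I,J_i).
\]
It remains to multiply by $|I|\,|J|$ and to sum.

For the second inequality take $I\in\cL^1_k$ with children $I_i$, take $J\in\cL^2_{k+1}$, and fix $y,y'\in J$. We use \eqref{square} with the roles of the variables interchanged, and Lemma \ref{l.hilb} with the zero operator and
\begin{gather*}
\lambda_i=|I_i|/|I|,\qquad a_i=f_{I_i}(y),\qquad b_i=f_{I_i}(y'),\\
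\xi_i=\fint_{I_i}W_{k+1,k+1}(x,y)W_{k+1,k+1}(x,y')\kappa(g_J(x))\,dx .
\end{gather*}
By \eqref{xstep} this gives $\cB_{k,k+1}(I,J)\le\sum\lambda_i\cB_{k+1,k+1}(I_i,J)$, and \eqref{mono} is proved.

Let us look at the two ends of the chain. Since $f_0=g_0=0$, two applications of the Cauchy--Schwarz inequality give
\[
\cB_{0,0}\ge\Bigl(\int\Bigl(\int W_{0,0}(x,y)\,dx\Bigr)^2dy\Bigr)^2\ge\Bigl(\int_RW_{0,0}\Bigr)^4 .
\]
At the other end $W_{N,N}=1$, and for numbers of modulus at most $1/20$
\[
\frac1{(1-zz')(1-tt')}\le1+z^2+z'^2+t^2+t'^2 .
\]
Therefore $\cB_{N,N}\le1+2\|f_N\|_2^2+2\|g_N\|_2^2$.
\end{proof}

\subsection{Two consequences}

\begin{cor}\label{c.exp}
There are absolute constants $c,C>0$ such that for real $F,G$ with $|F|,|G|\le1$, for $m<n$ and $I\in\cL^1_m$, $J\in\cL^2_m$,
\[
\fint_{I\times J}\exp\bigl(c\,|\pi_{m,n}(F,G)|\bigr)\le C .
\]
\end{cor}

\begin{proof}
We can assume $m=0$, $n=N$, $R=I\times J$. Let $f_k=(\E^1_kF-\E^1_0F)/40$ and $g_k=(\E^2_kG-\E^2_0G)/40$, so that $|\pi_{0,N}-1600\,\Pi(f,g)|\le2$. Put $Q=K(Sf)^2+K(Sg)^2$. Theorem \ref{t.exp} for $\pm f$ and $g$ gives $\int e^{|\Pi(f,g)|-Q}\le4$. By H\"older's inequality
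\[
\int e^{\theta|\Pi(f,g)|}\le4^\theta\Bigl(\int e^{\theta Q/(1-\theta)}\Bigr)^{1-\theta},
\]
and for a small absolute $\theta>0$ the right side is bounded by \eqref{garsia}.
\end{proof}

In what follows we need a version whose right side is small when $f$ and $g$ live on small sets.

\begin{cor}\label{c.mom}
Let $f_0=g_0=0$ and $Sf,Sg\le1$. Then for $2\le t<\infty$
\[
\int_R|\Pi(f,g)|^t\le C_t\bigl(\|Sf\|_2^2+\|Sg\|_2^2\bigr).
\]
\end{cor}

\begin{proof}
Let $E=\|Sf\|_2^2+\|Sg\|_2^2$ and $\lambda\ge1$. Stop each of the two martingales when its modulus first exceeds $\lambda$, and divide it by $40\lambda$. The jumps of $f$ and $g$ are at most $1$, so the resulting martingales $\wt f$, $\wt g$ are bounded by $1/20$. The function $Q=K(S\wt f)^2+K(S\wt g)^2$ satisfies $Q\le K$ and $\int Q\le KE$. Theorem \ref{t.exp} for $\pm\wt f$ and $\wt g$ gives
\[
\int e^{-Q}\cosh\Pi(\wt f,\wt g)\le1+E .
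\]
Subtracting $\int e^{-Q}\ge1-KE$ we obtain $\int(\cosh\Pi(\wt f,\wt g)-1)\le CE$.

Let $h=\max(f^*,g^*)$. No stopping occurs where $h\le\lambda$, and $|z|^t\le C_t(\cosh z-1)$. So for all $t\ge2$
\[
\int_{\{h\le\lambda\}}|\Pi(f,g)|^t\le C_t\lambda^{2t}E .
\]
This takes care of the set $\{h\le1\}$. By \eqref{bdg} we have $\int h^{4t+2}\le C_tE$. Hence for $i\ge1$
\[
\int_{\{2^{i-1}<h\le2^i\}}|\Pi(f,g)|^t
\le\Bigl(\int_{\{h\le2^i\}}|\Pi(f,g)|^{2t}\Bigr)^{1/2}|\{h>2^{i-1}\}|^{1/2}\le C_t2^{-i}E,
\]
and we sum over $i$.
\end{proof}

\section{Variation of the area}\label{s.area}

For $m<n$ let $f^{m,n}$ be the sequence that starts from $0$, has the increments $\Delta_kf$ for $m<k\le n$, and has no other increments. Define the \emph{area}
\[
A_{m,n}(f,g)=\sum_{m<k\le n}(f_{k-1}-f_m)\Delta_kg=\Pi(f^{m,n},g^{m,n}).
\]

\begin{thm}\label{t.area}
Let $p,q\in[1,\infty)$, $1/r=1/p+1/q$ and $1<\rho<\infty$. Then for any $1$-martingale $f$ and any $2$-martingale $g$
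\begin{equation}\label{area}
\|V^\rho(A(f,g))\|_r\le C\|f^*\|_p\|g^*\|_q,\qquad\|V^{2\rho}(f)\|_p\le C\|f^*\|_p,
\end{equation}
where $C=C(p,q,\rho)$.
\end{thm}

The second inequality is due to L\'epingle \cite{Le}; the proof gives it at no extra cost. The left sides depend only on increments, so we assume in this section that $f_0=g_0=0$.

The area is adapted to neither of the two filtrations, so we cannot stop when it becomes large. Instead we cut $f$ and $g$ into small pieces separately, and estimate all pairs of pieces at once. The high moments in Corollary \ref{c.mom} pay for the number of pairs.

\subsection{Cutting a non-homogeneous martingale}
We write $\E_k$ for $\E^1_k$. Define the \emph{clock} of $f$ by
\[
c_0=0,\qquad\delta_k=c_k-c_{k-1}=(\Delta_kf)^2+\E_{k-1}(\Delta_kf)^2,\qquad\sigma(f)=c_N^{1/2}.
\]
Let $\cW$ be the collection of the dyadic intervals $[2^ni,2^n(i+1))$, $n\in\Z$, $i\ge1$. For $w\in\cW$ define a $1$-martingale $f^w$ by $f^w_0=0$ and
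\[
\Delta_kf^w=\1_w(c_{k-1})\,(z_k-\E_{k-1}z_k),\qquad z_k=\Delta_kf\cdot\1_{\{(\Delta_kf)^2\le|w|\}} .
\]

For a bounded open interval $u\subset(0,\infty)$ let $\cW(u)\subset\cW$ be the collection of the maximal dyadic intervals contained in $u$. They form a partition of $u$, and the dyadic parent of each of them contains an endpoint of $u$. So there are at most two of each length, all points of $w\in\cW(u)$ lie within $2|w|$ of an endpoint of $u$, and
\begin{equation}\label{whit}
\sum_{w\in\cW(u)}|w|^\alpha\le C_\alpha|u|^\alpha,\qquad\alpha>0 .
\end{equation}
For empty $u$ the collection $\cW(u)$ is empty.

\begin{lm}\label{l.cut}
The following holds at almost every point of $R$.
\begin{enumerate}
\item For $w\in\cW$ we have $Sf^w\le3|w|^{1/2}$, and $f^w=0$ if $\sigma(f)^2<\inf w$.
\item If $m<n$ and $u=(c_m,c_n)$, then
\[
f^{m,n}=\sum_{w\in\cW(u)}f^w+v,\qquad V^1(v)\le C|u|^{1/2},
\]
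with an absolute constant $C$. The sum has finitely many non-zero terms.
\end{enumerate}
\end{lm}

\begin{proof}
We say that the step $k$ \emph{belongs} to $w$ if $c_{k-1}\in w$. Such a step is \emph{inner} if $c_k\in w$, and \emph{outgoing} otherwise. The sum of $\delta_k$ over the inner steps is less than $|w|$, and there is at most one outgoing step. Since
\[
|\Delta_kf^w|^2\le\min(2\delta_k,4|w|),
\]
we get $(Sf^w)^2\le6|w|$. The rest of (i) is clear from the definition.

In (ii) at most $N$ intervals of $\cW(u)$ have a step belonging to them, so the sum is finite. The steps with $\delta_k=0$ contribute nothing to any of the sequences, and we discard them. For the other steps, $m<k\le n$ if and only if $c_{k-1}\in[c_m,c_n)$. In particular $\Delta_kv=0$ unless $m<k\le n$. At most one step has $c_{k-1}=c_m$, and for it $|\Delta_kv|=|\Delta_kf|\le|u|^{1/2}$.

Each of the remaining steps belongs to exactly one $w\in\cW(u)$, and then
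\[
\Delta_kv=y_k-\E_{k-1}y_k,\qquad y_k=\Delta_kf\cdot\1_{\{(\Delta_kf)^2>|w|\}} .
\]
For an inner step $y_k=0$ at our point, and $|\E_{k-1}y_k|\le\delta_k|w|^{-1/2}$. So the inner steps of $w$ contribute at most $|w|^{1/2}$ to $V^1(v)$, and we sum these bounds by \eqref{whit}.

For an outgoing step we use $|\Delta_kv|\le(2\delta_k)^{1/2}$. Let $i\ge1$ and $h=2^{-i}|u|$, and let us count the outgoing steps with $\delta_k>h$. At most $2(i+1)$ of them belong to intervals with $|w|\ge h$. For the others the points $c_{k-1}$ are within $2h$ of an endpoint of $u$ and more than $h$ apart, so there are at most $4$ of them. Since $\delta_k\le|u|$, the outgoing steps contribute at most
\[
\sum_{i\ge1}(2i+6)\bigl(2^{2-i}|u|\bigr)^{1/2}\le C|u|^{1/2}.\qedhere
\]
\end{proof}

\subsection{All pairs of pieces}
Define $\sigma(g)$ and $g^w$ in the same way, using $\E^2_k$ and the clock of $g$. Put $\alpha=1/(2\rho)$, $\beta=1-2\alpha\in(0,1)$, and
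\[
X_f=\sup_{w\in\cW}\frac{(f^w)^*}{|w|^\alpha},\qquad
X_g=\sup_{w\in\cW}\frac{(g^w)^*}{|w|^\alpha},\qquad
Y=\sup_{w,w'\in\cW}\frac{|\Pi(f^w,g^{w'})|}{|w|^\alpha|w'|^\alpha}.
\]
The next lemma is a form of Kolmogorov's continuity argument.

\begin{lm}\label{l.kolm}
If $\|\sigma(f)\|_p=\|\sigma(g)\|_q=1$, then
\[
\|X_f^{1/\beta}\|_p+\|X_g^{1/\beta}\|_q+\|Y^{1/\beta}\|_r\le C(p,q,\rho).
\]
\end{lm}

\begin{proof}
For $\mu,\nu\in\Z$ put
\begin{gather*}
E_\mu=\{\sigma(f)^2\ge2^\mu\},\qquad E'_\nu=\{\sigma(g)^2\ge2^\nu\},\\
a_\mu=2^{\mu p/2}|E_\mu|,\qquad b_\nu=2^{\nu q/2}|E'_\nu| .
\end{gather*}
By the normalization $\sum a_\mu+\sum b_\nu\le C$. Fix $\eta>0$ such that $r/p\pm\eta\in(0,1)$. Then fix $t>\max(2,p,q)/\beta$ so large that $r/p\pm\eta\in[\e,1-\e]$, where $\e=r/(\beta t)$.

Let $\cW_\mu$ consist of the dyadic subintervals of $[2^\mu,2^{\mu+1})$; these collections form a partition of $\cW$. Since $\beta t>2$,
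\begin{equation}\label{count}
\sum_{w\in\cW_\mu}(2^{-\mu}|w|)^{\beta t/2}=\sum_{i\ge0}2^i2^{-i\beta t/2}\le C .
\end{equation}
Let $X_\mu$ be $2^{-\mu\beta/2}$ times the supremum defining $X_f$, restricted to $w\in\cW_\mu$. Let $Y_{\mu\nu}$ be $2^{-(\mu+\nu)\beta/2}$ times the supremum defining $Y$, restricted to $\cW_\mu\times\cW_\nu$. By Lemma \ref{l.cut}(i) these functions vanish outside $E_\mu$ and $E_\mu\cap E'_\nu$ respectively.

For $w\in\cW_\mu$, $w'\in\cW_\nu$ the same lemma, \eqref{bdg} and Corollary \ref{c.mom} give
\begin{gather*}
\int\bigl((f^w)^*\bigr)^t\le C|w|^{t/2}|E_\mu|,\\
\int|\Pi(f^w,g^{w'})|^t\le C(|w|\,|w'|)^{t/2}\bigl(|E_\mu|+|E'_\nu|\bigr).
\end{gather*}
We replace the suprema by sums and use \eqref{count}, noting that $1/2-\alpha=\beta/2$. This yields
\[
\int X_\mu^t\le C|E_\mu|,\qquad\int Y_{\mu\nu}^t\le C\bigl(|E_\mu|+|E'_\nu|\bigr).
\]

By H\"older's inequality $\int X_\mu^{p/\beta}\le C|E_\mu|$, so
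\[
\int X_f^{p/\beta}\le\sum_\mu2^{\mu p/2}\int X_\mu^{p/\beta}\le C\sum_\mu a_\mu\le C .
\]
The function $X_g$ is treated in the same way. Next, for any $\theta\in[\e,1-\e]$,
\[
\int Y_{\mu\nu}^{r/\beta}\le C\bigl(|E_\mu|+|E'_\nu|\bigr)^\e\,|E_\mu\cap E'_\nu|^{1-\e}\le C|E_\mu|^\theta|E'_\nu|^{1-\theta}.
\]
Take $\theta=r/p+\eta$ if $\mu p\ge\nu q$, and $\theta=r/p-\eta$ otherwise. Then
\[
2^{(\mu+\nu)r/2}|E_\mu|^\theta|E'_\nu|^{1-\theta}=2^{-\eta|\mu p-\nu q|/2}a_\mu^\theta b_\nu^{1-\theta},
\]
and therefore
\[
\int Y^{r/\beta}\le\sum_{\mu,\nu}2^{(\mu+\nu)r/2}\int Y_{\mu\nu}^{r/\beta}
\le C\sum_{\mu,\nu}2^{-\eta|\mu p-\nu q|/2}(a_\mu+b_\nu)\le C.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t.area}}

\subsubsection{Estimates in terms of the clocks}
We first show that
\begin{equation}\label{area-s}
\|V^\rho(A(f,g))\|_r\le C\|\sigma(f)\|_p\|\sigma(g)\|_q,\qquad\|V^{2\rho}(f)\|_p\le C\|\sigma(f)\|_p .
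\end{equation}
By homogeneity we can assume that $\|\sigma(f)\|_p=\|\sigma(g)\|_q=1$.

Fix a point of $R$ and $m<n$. Let $u$ and $u'$ be the corresponding intervals on the clocks of $f$ and $g$. By Lemma \ref{l.cut} we can write $f^{m,n}=\bar f+v$ and $g^{m,n}=\bar g+v'$, where $\bar f$ and $\bar g$ are the sums of pieces. By \eqref{whit} and $|u|\le\sigma(f)^2$,
\[
\bar f^*\le CX_f|u|^\alpha,\qquad V^1(v)\le C\sigma(f)^\beta|u|^\alpha,\qquad|\Pi(\bar f,\bar g)|\le CY|u|^\alpha|u'|^\alpha ,
\]
and similarly for $\bar g$ and $v'$. Put
\[
Z_f=X_f+\sigma(f)^\beta,\qquad Z_g=X_g+\sigma(g)^\beta,\qquad Z=Y+Z_fZ_g .
\]
Estimating by \eqref{bv} the three terms of $\Pi(\bar f+v,\bar g+v')$ that contain $v$ or $v'$, we get
\[
|f_n-f_m|\le CZ_f|u|^\alpha,\qquad|A_{m,n}(f,g)|\le CZ|u|^\alpha|u'|^\alpha .
\]

For $n_0<\dots<n_L$ the corresponding intervals $u_i$ are disjoint, and so are the $u_i'$. Hence $\sum|u_i|\le\sigma(f)^2$ and $\sum(|u_i||u_i'|)^{1/2}\le\sigma(f)\sigma(g)$. Since $\alpha\rho=1/2$ and $1/\rho=1-\beta$, we conclude that
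\begin{align*}
V^{2\rho}(f)&\le CZ_f\,\sigma(f)^{1-\beta}\le C\bigl(Z_f^{1/\beta}+\sigma(f)\bigr),\\
V^\rho(A(f,g))&\le CZ\,(\sigma(f)\sigma(g))^{1-\beta}\le C\bigl(Z^{1/\beta}+\sigma(f)\sigma(g)\bigr).
\end{align*}
Now \eqref{area-s} follows from Lemma \ref{l.kolm} and H\"older's inequality.

\subsubsection{Removing large jumps}
On a non-homogeneous lattice $\|\sigma(f)\|_p$ is not controlled by $\|f^*\|_p$ if $p<2$; compare with \cite[Section 4.1]{Tr}. So we use the decomposition of Davis \cite{Da}: $f=f'+f''$, where $f'$, $f''$ are $1$-martingales starting from $0$ and
\begin{equation}\label{davis}
\|(f')^*\|_p+\|\sigma(f')\|_p+\|V^1(f'')\|_p\le C_p\|f^*\|_p .
\end{equation}

Let us recall its proof. Put $D_0=0$, $D_k=\max_{i\le k}|\Delta_if|$, and
\[
h_k=\Delta_kf\cdot\1_{\{|\Delta_kf|>2D_{k-1}\}},\qquad\Delta_kf''=h_k-\E_{k-1}h_k .
\]
Then $|h_k|\le2(D_k-D_{k-1})$ and $D_N\le2f^*$, so \eqref{doob} gives the bound for $V^1(f'')$. The bounds for $(f')^*$ and, by \eqref{bdg}, for $Sf'$ follow. It remains to estimate $H=(\sum\E_{k-1}(\Delta_kf')^2)^{1/2}$. For $p\ge2$ we use \eqref{doob} again. For $p<2$ we stop $f'$ as soon as $4D_k$ or its square function exceeds $\lambda$. Since $|\Delta_kf'|\le4D_{k-1}$, the stopped square function is at most $\sqrt2\lambda$, and Chebyshev's inequality gives
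\[
|\{H>\lambda\}|\le|\{Sf'+4D_N>\lambda\}|+\lambda^{-2}\int\min\bigl((Sf')^2,2\lambda^2\bigr).
\]
Integration against $\lambda^{p-1}d\lambda$ completes the proof of \eqref{davis}.

Decompose $g=g'+g''$ in the same way. Then
\[
A(f,g)=A(f',g')+A(f'',g)+A(f',g'').
\]
The first term is estimated by \eqref{area-s} and \eqref{davis}. For the other two we use $V^\rho\le V^1$ and \eqref{bv}:
\[
V^1(A(f'',g))\le4V^1(f'')\,g^*,\qquad V^1(A(f',g''))\le2(f')^*\,V^1(g'').
\]
H\"older's inequality now gives the first estimate in \eqref{area}. The second one follows from $V^{2\rho}(f)\le V^{2\rho}(f')+V^1(f'')$. \qed

\section{\texorpdfstring{$L^p$}{Lp} bounds of twisted paraproducts}

\begin{thm}\label{t.main}
Let $d\ge2$, $p_j\in[1,\infty)$, $1/r=\sum_{j=1}^d1/p_j$ and $s>2$. Then for arbitrary lattices and $F_j\in L^{p_j}(\X)$
\begin{equation}\label{main}
\bigl\|V^s\bigl(\pi(F_1,\dots,F_d)\bigr)\bigr\|_r\le C\prod_{j=1}^d\|M^jF_j\|_{p_j},
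\end{equation}
where $C$ depends only on $d$, $s$ and the exponents $p_j$. If the right side is finite, the series \eqref{pi} converges a.e.\ and in $L^r$. In particular, if all $p_j>1$, then
\[
\|\pi(F_1,\dots,F_d)\|_r\le C\prod_{j=1}^d\|F_j\|_{p_j}.
\]
\end{thm}

We will bound $V^s(\pi)$ pointwise by the quantities from Theorem \ref{t.area}. The tool is the following lemma, which goes back to Young \cite{Y}.

\begin{lm}\label{l.sew}
Let $\theta>1$, $\Gamma\ge0$, $\omega(m,n)\ge0$, and suppose that for $0\le m<k<n\le N$
\[
\omega(m,k)+\omega(k,n)\le\omega(m,n),\qquad|\Xi_{m,k}+\Xi_{k,n}-\Xi_{m,n}|\le\Gamma\omega(m,n)^\theta .
\]
Then $\bigl|\sum_{m<k\le n}\Xi_{k-1,k}-\Xi_{m,n}\bigr|\le C_\theta\Gamma\omega(m,n)^\theta$.
\end{lm}

\begin{proof}
A partition $m=n_0<\dots<n_L=n$ with $L\ge2$ has a point $n_i$, $0<i<L$, such that $\omega(n_{i-1},n_{i+1})\le2\omega(m,n)/(L-1)$. Deleting this point changes $\sum\Xi_{n_{i-1},n_i}$ by at most $\Gamma(2\omega(m,n)/(L-1))^\theta$. Start from the finest partition, delete the points one at a time, and add the errors.
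\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
We can assume that the $F_j$ are real and, since $V^s$ decreases in $s$, that $s<3$. By monotone convergence it is enough to treat finitely many generations, which we number $0,\dots,N$. It is also enough to treat one box $R$ of generation $0$: the $r$th powers of the estimates on the boxes are summed by H\"older's inequality with the exponents $p_j/r$. Both sides of \eqref{main} scale in the same way, so we are in the situation of Section \ref{s.box}.

Let $f^j_k=\E^j_kF_j$ and $g=f^d$, and for $j<d$ let $A^j=A(f^j,g)$. Put
\[
H_j=(f^j)^*+V^s(f^j),\qquad L_j=V^{s/2}(A^j),\qquad
\Gamma=\prod_{j\le d}H_j+\sum_{j<d}L_j\prod_{i<d,\ i\ne j}H_i .
\]
Apply Theorem \ref{t.area} with $\rho=s/2$ in the variables $x_j,x_d$, and integrate in the remaining variables using H\"older's inequality. With $1/r_j=1/p_j+1/p_d$ we get
\[
\|L_j\|_{r_j}\le C\|M^jF_j\|_{p_j}\|M^dF_d\|_{p_d}.
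\]
In the same way $\|H_j\|_{p_j}\le C\|M^jF_j\|_{p_j}$ for all $j\le d$. Hence $\|\Gamma\|_r\le C\prod\|M^jF_j\|_{p_j}$, and it suffices to prove that $V^s(\pi)\le C\Gamma$ at every point.

Fix a point. Let $V_{[m,n]}$ denote the variation restricted to the indices in $[m,n]$, and define, omitting the terms with zero denominators,
\[
\omega(m,n)=\sum_{j\le d}\Bigl(\frac{V^s_{[m,n]}(f^j)}{H_j}\Bigr)^s+\sum_{j<d}\Bigl(\frac{V^{s/2}_{[m,n]}(A^j)}{L_j}\Bigr)^{s/2}.
\]
This function is superadditive, as Lemma \ref{l.sew} requires, $\omega\le2d$, and
\begin{equation}\label{ctrl}
|f^j_n-f^j_m|\le H_j\,\omega(m,n)^{1/s},\qquad|A^j_{m,n}|\le L_j\,\omega(m,n)^{2/s}.
\end{equation}
Let $P_k=\prod_{j<d}f^j_k$, and let $P^j_k$ be the same product without the factor $f^j_k$. Put
\[
\Xi_{m,n}=P_m(g_n-g_m)+\sum_{j<d}P^j_mA^j_{m,n}.
\]
Since $A^j_{k-1,k}=0$, we have $\pi_{m,n}=\sum_{m<k\le n}\Xi_{k-1,k}$. The identity
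\[
A^j_{m,n}=A^j_{m,k}+A^j_{k,n}+(f^j_k-f^j_m)(g_n-g_k)
\]
shows that $\Xi_{m,k}+\Xi_{k,n}-\Xi_{m,n}$ equals
\[
\Bigl(P_k-P_m-\sum_{j<d}P^j_m(f^j_k-f^j_m)\Bigr)(g_n-g_k)+\sum_{j<d}(P^j_k-P^j_m)A^j_{k,n}.
\]
Substitute $f^j_k=f^j_m+(f^j_k-f^j_m)$ in $P_k$ and $P^j_k$, and expand. Every term left in the large parentheses contains at least two increments, and every term left in $P^j_k-P^j_m$ contains at least one. So by \eqref{ctrl} the whole expression is at most $C\Gamma\omega(m,n)^{3/s}$ in modulus. Also $|\Xi_{m,n}|\le C\Gamma\omega(m,n)^{1/s}$.

As $3/s>1$, Lemma \ref{l.sew} gives $|\pi_{m,n}|\le C\Gamma\omega(m,n)^{1/s}$. By superadditivity $V^s(\pi)\le C\Gamma$, which proves \eqref{main}.

At a point where $V^s(\pi)$ is finite, the series \eqref{pi} satisfies the Cauchy criterion at both ends. Its partial sums are dominated by $V^s(\pi)$, so it also converges in $L^r$.
\end{proof}

\begin{rem}\label{r.gen}
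On a box we used only that each factor is a probability space with an increasing sequence of finite partitions. So for $p_j>1$ the bound $\|V^s(\pi)\|_r\le C\prod\|F_j\|_{p_j}$ remains true if some of the factors are probability spaces with arbitrary filtrations $\mathfrak A_0\subset\dots\subset\mathfrak A_N$. Indeed, the filtrations made of finite algebras $\mathfrak A_k'\subset\mathfrak A_k$ form a directed set. Along it the conditional expectations converge strongly in $L^{p_j}$, and Fatou's lemma applies.
\end{rem}

\section{Singular integrals and ergodic averages}

\subsection{Singular integrals}
Let $\sym$ be a smooth function on $\R^d\setminus\{0\}$ such that
\begin{equation}\label{symb}
|\partial^\gamma\sym(\xi)|\le C_\gamma|\xi|^{-|\gamma|}\qquad\text{for all multi-indices }\gamma,
\end{equation}
and let $\mathcal K$ be the tempered distribution with $\widehat{\mathcal K}=\sym$. For Schwartz functions $F_j$ on $\R^d$ let $T_\sym(F_1,\dots,F_d)(x)$ be the value of $\mathcal K$ on the Schwartz function $t\mapsto\prod_jF_j(x-t_je_j)$. This is the precise meaning of \eqref{sio}.

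\begin{thm}\label{t.sio}
Let $d\ge2$, $p_j\in(1,\infty)$ and $1/r=\sum1/p_j$. Then
\[
\|T_\sym(F_1,\dots,F_d)\|_r\le C\prod_{j=1}^d\|F_j\|_{p_j},
\]
where $C$ depends only on $d$, the $p_j$ and finitely many constants in \eqref{symb}.
\end{thm}

For a Schwartz function $\varphi$ on $\R$ let $Q_k[\varphi]$ be the Fourier multiplier with the symbol $\varphi(2^{-k}\xi)$, and let $\mathbb D_k$ be the averaging over the dyadic intervals of length $2^{-k}$. We need the inequality
\begin{equation}\label{jsw}
\Bigl\|\Bigl(\sum_{k\in\Z}\bigl|Q_k[\varphi]h-\varphi(0)\mathbb D_kh\bigr|^2\Bigr)^{1/2}\Bigr\|_p\le C\|h\|_p,\qquad1<p<\infty,
\end{equation}
in which $C$ is controlled by $p$ and a Schwartz seminorm of $\varphi$. For one fixed $\varphi_0$, the Fourier transform of a function in $C_c^\infty$ with integral $1$, this is the square function estimate of Jones, Seeger and Wright \cite{JSW}. For $\varphi-\varphi(0)\varphi_0$ it is the Littlewood--Paley inequality. A superscript $j$ will mean that an operator acts in $x_j$.

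\begin{proof}[Proof of Theorem \ref{t.sio}]
If the symbol is a product of functions of one variable, then $T_\sym$ is the product of the corresponding multipliers in $x_j$ applied to $F_j$. Also, bounded a.e.\ convergence of symbols implies pointwise convergence of $T_\sym(F_1,\dots,F_d)$. So we can use the standard decomposition into product symbols.

Take a smooth $\chi$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Replacing one factor at a time, we write $\prod\chi(\xi_j)-\prod\chi(2\xi_j)=\sum_{l=1}^d\Theta_l(\xi)$, where $\Theta_l$ is smooth and supported in $[-2,2]^d\cap\{|\xi_l|\ge1/2\}$. Then $\sum_{k,l}\Theta_l(2^{-k}\xi)=1$ for $\xi\ne0$. By symmetry and Fatou's lemma it is enough to treat finite sums $\sum_k\sym(\xi)\Theta_d(2^{-k}\xi)$.

For $n\in\Z$ let
\[
\varphi_n(t)=\chi(t/2)\,e^{2\pi int/8},\qquad\psi_n(t)=\bigl(\chi(t/2)-\chi(4t)\bigr)e^{2\pi int/8}.
\]
Expansion in a Fourier series on $[-4,4]^d$ gives, for all $\xi\in\R^d$,
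\[
\sym(2^k\xi)\Theta_d(\xi)=\sum_{\nu\in\Z^d}c_{k,\nu}\,\varphi_{\nu_1}(\xi_1)\cdots\varphi_{\nu_{d-1}}(\xi_{d-1})\psi_{\nu_d}(\xi_d).
\]
By \eqref{symb}, $\sup_k|c_{k,\nu}|$ decays faster than any power of $|\nu|$. Since $\|\cdot\|_r^{\min(r,1)}$ is subadditive, it suffices to estimate
\begin{equation}\label{model}
\sum_kc_k\Bigl(\prod_{j<d}Q^j_k[\varphi_{\nu_j}]F_j\Bigr)Q^d_k[\psi_{\nu_d}]F_d
\end{equation}
with a constant that grows polynomially in $\nu$. Here $|c_k|\le1$, and only finitely many $c_k$ are non-zero. We can also assume that $c_k=0$ unless $k=k_i:=5i+l$, where $l$ is fixed.

Let $G=\sum c_kQ^d_k[\psi_{\nu_d}]F_d$. By Mikhlin's theorem $\|G\|_{p_d}\le C(1+|\nu|)\|F_d\|_{p_d}$. Define
\begin{alignat*}{2}
\wt f^j_i&=Q^j_{k_{i+1}}[\varphi_{\nu_j}]F_j,&\qquad f^j_i&=\mathbb D^j_{k_{i+1}}F_j\qquad(j<d),\\
\wt f^d_i&=Q^d_{k_i}[\chi(\cdot/4)]G,&f^d_i&=\mathbb D^d_{k_i}G,
\end{alignat*}
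and let $\wt P_i=\prod_{j<d}\wt f^j_i$, $P_i=\prod_{j<d}f^j_i$. The function $\psi_n$ is supported in $1/4\le|t|\le4$, so $\Delta_i\wt f^d=c_{k_i}Q^d_{k_i}[\psi_{\nu_d}]F_d$. Thus \eqref{model} equals $\sum_{m<i\le n}\wt P_{i-1}\Delta_i\wt f^d$ for suitable $m$, $n$. With $h_i=\wt f^d_i-f^d_i$, summation by parts turns this into
\[
\sum P_{i-1}\Delta_if^d+\sum(\wt P_{i-1}-P_{i-1})\Delta_i\wt f^d-\sum h_i\Delta_iP+P_nh_n-P_mh_m .
\]

The first sum is $\pi_{m,n}(F_1,\dots,F_{d-1},G)$ for $32$-adic lattices, and Theorem \ref{t.main} applies to it. By the Cauchy--Schwarz inequality the other terms are at most $C\prod_{j\le d}\Phi_j$, where
\[
\Phi_j=(f^j)^*+Sf^j+\Bigl(\sum_i|\wt f^j_i-f^j_i|^2\Bigr)^{1/2}.
\]
The dyadic maximal and square function inequalities and \eqref{jsw} give $\|\Phi_j\|_{p_j}\le C(1+|\nu|)^C\|F_j\|_{p_j}$. H\"older's inequality completes the proof.
\end{proof}

\subsection{Ergodic--martingale paraproducts}
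The following setting is taken from \cite{KSt}. Let $\Omega$ be a probability space, let $U$ be the composition with a measure preserving map of $\Omega$, and let $\cG_0\supset\cG_1\supset\dots$ be $\sigma$-algebras whose conditional expectations commute with $U$. Fix $a>1$ and put $n_k=\lfloor a^k\rfloor$.

\begin{thm}\label{t.erg}
Let $F\in L^p(\Omega)$, $G\in L^q(\Omega)$, where $p,q\in(1,\infty)$, and let $1/r=1/p+1/q$. Then the series
\[
\sum_{k\ge0}\Bigl(\frac1{n_k}\sum_{0\le i<n_k}U^iF\Bigr)\bigl(\E(G|\cG_{k+1})-\E(G|\cG_k)\bigr)
\]
converges a.e.\ and in $L^r$.
\end{thm}

\begin{proof}
Let $V_N$ be the variation of order $3$ of the partial sums of the first $N$ terms. It is enough to show that $\|V_N\|_r\le C\|F\|_p\|G\|_q$ uniformly in $N$. We use Calder\'on's transference, as in \cite{KSt}.

On $\Z\times\Omega$ define $\mathbf F(i,\cdot)=U^iF$ and $\mathbf G(i,\cdot)=U^iG$ for $0\le i<2n_N$, and extend them by zero. Let $\wt f_k(i,\cdot)$ be the average of $\mathbf F$ over $i,\dots,i+n_k-1$. Let $f_k$ be its average over the dyadic blocks of length $2^{\lfloor\log_2n_k\rfloor}$, and let $g_k(i,\cdot)=\E(\mathbf G(i,\cdot)|\cG_k)$. The square function estimate of Jones, Kaufman, Rosenblatt and Wierdl \cite{JKRW} gives
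\[
\Bigl\|\Bigl(\sum_k|\wt f_k-f_k|^2\Bigr)^{1/2}\Bigr\|_p\le C(a,p)\|\mathbf F\|_p .
\]
Now write
\[
\wt f_k(g_{k+1}-g_k)=-f_{k+1}(g_k-g_{k+1})+(\wt f_k-f_{k+1})(g_{k+1}-g_k).
\]
With the order of the indices reversed, the first terms form a twisted paraproduct, to which Remark \ref{r.gen} applies. The sum of the moduli of the second terms is at most $\bigl((\sum|\wt f_k-f_k|^2)^{1/2}+Sf\bigr)Sg$. So the variation of the partial sums of the left side, $k<N$, has norm in $L^r(\Z\times\Omega)$ at most
\[
C\|\mathbf F\|_p\|\mathbf G\|_q=C(2n_N)^{1/r}\|F\|_p\|G\|_q .
\]
For $0\le i<n_N$ this variation equals $U^iV_N$, so its norm is at least $n_N^{1/r}\|V_N\|_r$.
\end{proof}

\subsection{Examples showing sharpness}\label{s.ex}
Let all $\X_j=[0,1)$, with the dyadic lattice and with trivial generations for $k\le0$. Given $\gamma_0,\dots,\gamma_n\in[-1,1]$, consider the function equal to $\gamma_n$ on $[0,2^{-n})$ and to $2\gamma_k-\gamma_{k+1}$ on $[2^{-k-1},2^{-k})$, $0\le k<n$. It is bounded by $3$, and its average over $[0,2^{-k})$ is $\gamma_k$ for $0\le k\le n$. The numbers $\gamma_k$ may depend on the other variables.

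Take $F(x)$ and $G(y)$ of this form with $\gamma_k=(-1)^k$. Then $|\pi_{0,n}(F,G)|=2n$ on a square of area $4^{-n}$. So the exponential order of integrability in Corollary \ref{c.exp} is the best possible.

Next we show that $\pi$ is unbounded if some $p_j=\infty$; for $d=2$ this is due to Kova\v c \cite{K}, whose example we adapt. Let $\e_k$ be the Rademacher functions. Let $\tau$ be the first $k\le n$ with $|\e_1+\dots+\e_k|\ge2\sqrt n$, and $\tau=n$ if there is none. Put $h=\sum_{k\le\tau}\e_k$. Then $|h|\le3\sqrt n$, and by Kolmogorov's inequality $\tau=n$ on a set of measure at least $3/4$.

Let $p_j=\infty$ and $\Sigma=\{x:x_j<2^{-n}\}$. We take for $F_j$ the above function of $x_j$, with the following choices.
\begin{enumerate}
\item If $j<d$, let $\gamma_k=\e_{k+1}(x_d)$ and $F_d=\1_\Sigma\,h(x_d)$.
\item If $j=d$, let $\gamma_0=0$, $\gamma_k=\e_k(x_1)$ for $k\ge1$, and $F_1=\1_\Sigma\,h(x_1)$.
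\end{enumerate}
All the remaining functions are equal to $\1_\Sigma$. On $\Sigma$ we get $\pi=\tau(x_d)$ in the first case and, summing by parts, $\pi=(h\e_n-\tau)(x_1)$ in the second. In both cases, for large $n$,
\[
\|\pi(F_1,\dots,F_d)\|_r\ge cn|\Sigma|^{1/r},\qquad\prod_{i=1}^d\|F_i\|_{p_i}\le9\sqrt n\,|\Sigma|^{1/r}.
\]
So the restriction $p_j<\infty$ in Theorem \ref{t.main} is necessary.

\begin{thebibliography}{99}

\bibitem{Be} F.~Bernicot, \emph{Fiber-wise Calder\'on--Zygmund decomposition and application to a bi-dimensional paraproduct}, Illinois J. Math. \textbf{56} (2012).

\bibitem{Bu} D.~L. Burkholder, \emph{Distribution function inequalities for martingales}, Ann. Probab. \textbf{1} (1973).

\bibitem{CWW} S.-Y.~A. Chang, J.~M. Wilson and T.~H. Wolff, \emph{Some weighted norm inequalities concerning the Schr\"odinger operators}, Comment. Math. Helv. \textbf{60} (1985).

\bibitem{Da} B.~Davis, \emph{On the integrability of the martingale square function}, Israel J. Math. \textbf{8} (1970).

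\bibitem{DeT} C.~Demeter and C.~Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. \textbf{132} (2010).

\bibitem{DMT} Y.~Do, C.~Muscalu and C.~Thiele, \emph{Variational estimates for paraproducts}, Rev. Mat. Iberoam. \textbf{28} (2012).

\bibitem{DST} P.~Durcik, L.~Slav\'ikov\'a and C.~Thiele, \emph{Local bounds for singular Brascamp--Lieb forms with cubical structure}, Math. Z. \textbf{302} (2022).

\bibitem{DT} P.~Durcik and C.~Thiele, \emph{Singular Brascamp--Lieb inequalities with cubical structure}, Bull. Lond. Math. Soc. \textbf{52} (2020).

\bibitem{Ga} A.~M. Garsia, \emph{Martingale inequalities: Seminar notes on recent progress}, Benjamin, 1973.

\bibitem{Gu} M.~Gubinelli, \emph{Controlling rough paths}, J. Funct. Anal. \textbf{216} (2004).

\bibitem{JKRW} R.~L. Jones, R.~Kaufman, J.~M. Rosenblatt and M.~Wierdl, \emph{Oscillation in ergodic theory}, Ergodic Theory Dynam. Systems \textbf{18} (1998).

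\bibitem{JSW} R.~L. Jones, A.~Seeger and J.~Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. \textbf{360} (2008).

\bibitem{K} V.~Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. \textbf{28} (2012).

\bibitem{KSk} V.~Kova\v c and K.~A. \v Skreb, \emph{One modification of the martingale transform and its applications to paraproducts and stochastic integrals}, J. Math. Anal. Appl. \textbf{426} (2015).

\bibitem{KSt} V.~Kova\v c and M.~Stip\v ci\'c, \emph{Convergence of ergodic--martingale paraproducts}, Statist. Probab. Lett. \textbf{164} (2020).

\bibitem{KZ} V.~Kova\v c and P.~Zorin-Kranich, \emph{Variational estimates for martingale paraproducts}, Electron. Commun. Probab. \textbf{24} (2019).

\bibitem{Le} D.~L\'epingle, \emph{La variation d'ordre $p$ des semi-martingales}, Z. Wahrsch. Verw. Gebiete \textbf{36} (1976).

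\bibitem{Ly} T.~J. Lyons, \emph{Differential equations driven by rough signals}, Rev. Mat. Iberoam. \textbf{14} (1998).

\bibitem{OA} OpenAI, \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Tr} S.~Treil, \emph{Commutators, paraproducts and BMO in non-homogeneous martingale settings}, arXiv:1007.1210.

\bibitem{Y} L.~C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. \textbf{67} (1936).

\end{thebibliography}

\end{document}
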